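\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\precprec}{\prec\mathrel{\mkern-5mu}\prec}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\,\mathrm d}

\title{On Gaussian primes with a coordinate in a set sparser than the squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a lower bound of the expected order for the number of primes $a^2+b^2$ with $b$ in any set of at least $H^{1/2-\delta}$ integers of size $H$, provided that the set does not concentrate on the multiples of a large integer. The previous exponent for general sets was $4/5$. Thus the existence of infinitely many Friedlander--Iwaniec primes does not depend on the special structure of the squares, and it persists for sparser sets. The main new ingredient is a trilinear estimate for Gaussian integers in narrow sectors.
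\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study prime values of the quadratic polynomials $n^2+b^2$, where $b$ runs over a sparse set about which almost nothing is assumed.

Landau asked whether the single value $b=1$ already gives infinitely many primes. One way to approach this is to keep the polynomial and settle for a large prime factor, as in the work of Grimmelt and Merikoski \cite{GM}. Another is to insist on primes and use as few polynomials as possible. Grimmelt, Merikoski, Pandey, and Pascadi \cite{GMPP} recently found primes $n^2+h\leq X$ for almost all $h\leq X^{2/5}$. For $h=b^2$ the question is how small a set $\B$ of values $b\asymp H$ can be.

Fouvry and Iwaniec \cite{FoI} allowed any set of density $(\log H)^{-A}$, and Friedlander and Iwaniec \cite{FI} reached $|\B|\asymp H^{1/2}$ for the set of squares. The variants due to Heath-Brown and Li \cite{HBL}, Pratt \cite{Pratt}, and Merikoski \cite{Mpoly} also depend on the structure of a particular set. For general sets Merikoski \cite{Msparse} obtained the size $H^{1-\delta}$ for a small $\delta>0$, and an asymptotic formula for $|\B|\geq H^{4/5+\eps}$ if $\B$ does not concentrate on the multiples of a large integer.

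We go below the density of the squares for general sets, under a somewhat stronger condition of the same kind. For $0<\eta\leq 1/2$ we call a set of integers $\B\subseteq(H,2H]$ \emph{$\eta$-spread} if
\begin{align}\label{eq:spread}
\#\{b\in\B: d\mid b\}\leq(\log H)^{1/\eta}\,d^{-\eta}\,|\B|\qquad\text{for all }d\geq1.
\end{align}
Nothing is required of the other residue classes, or of the position of $\B$ in the interval. With $\chi$ the non-trivial character modulo $4$, the singular series of $n^2+b^2$ is
\[
\Sg(b):=\prod_{p\nmid 2b}\Bigl(1-\frac{\chi(p)}{p-1}\Bigr).
\]

\begin{theorem}\label{thm:main}
There are absolute constants $\delta,c_0>0$ with the following property. Let $H$ be large in terms of $\eta$, and let $\B\subseteq(H,2H]$ be $\eta$-spread with $|\B|\geq H^{1/2-\delta}$. Then
\[
\#\bigl\{(a,b):1\leq a\leq 2H^{5/2},\ b\in\B,\ a^2+b^2\text{ is prime}\bigr\}\geq c_0\frac{H^{5/2}}{\log H}\sum_{b\in\B}\Sg(b).
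\]
\end{theorem}

A standard sieve gives an upper bound of the same order. The primes have size $X=H^5$, so the sequence may have fewer than $X^{3/5}$ terms. This can be compared with $X^{3/4}$ in \cite{FI} and $X^{43/67+\eps}$ in the work of Li \cite{Li}. Unlike in \cite{FI}, we do not get an asymptotic formula, and our method needs $a$ to be much larger than $b$. We have not computed $\delta$.

Since large sets of primes are spread, we obtain a bound beyond the square root for the exceptional set in the following version of Landau's problem.

\begin{corollary}\label{cor:exc}
For all but $O(H^{1/2-\delta})$ primes $\ell\leq H$, there are $\gg\ell^{5/2}/\log\ell$ positive integers $n\leq2\ell^{5/2}$ for which $n^2+\ell^2$ is prime.
\end{corollary}

For explicit sets \eqref{eq:spread} is usually easy to check.

\begin{corollary}\label{cor:ex}
There are infinitely many primes $a^2+b^2$ in each of the following cases.
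\begin{enumerate}
\item[(i)] $b=g(p)$ with $p$ prime, for any given $g\in\Z[x]$ of degree two.
\item[(ii)] All digits of $b$ in base $q$ lie in a given set of at least $q^{1/2-\delta/2}$ digits.
\end{enumerate}
\end{corollary}

The case $g(p)=p^2$ is due to Heath-Brown and Li \cite{HBL}, and $b=y^2+1$ with an unrestricted integer $y$ is treated in \cite{Mpoly}. In base ten, (ii) lets us forbid six digits, where \cite{Pratt} allows three.

\subsection{Type I and trilinear estimates}
Throughout we fix $0<\eps\leq10^{-3}$ and an $\eta$-spread set $\B\subseteq(H,2H]$, and we put
\[
X=H^5,\qquad L=\log X,\qquad B=|\B|\geq X^{1/10-\eps/5},\qquad \Sg=\sum_{b\in\B}\Sg(b).
\]
Then $B/L\ll\Sg\ll BL$. Let $\varrho(n)$ be the number of roots of $\nu^2+1\equiv0\pmod n$. We compare
\[
r(n):=\#\{(a,b)\in\Z\times\B:a^2+b^2=n,\ \gcd(a,b)=1\}\quad\text{with}\quad r^\sharp(n):=\frac{\Sg\,\varrho(n)}{\sqrt n}.
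\]
Fix a non-zero smooth $W:\R\to[0,1]$ supported on $[1,2]$, and let $I_b=\int_\R W((t^2+b^2)/X)\d t$. The first estimate follows from the known method of \cite{FoI,FI,Msparse}.

\begin{theorem}[Type I estimate]\label{thm:typeI}
We have
\[
\sum_{d\leq X^{3/5-\eps/2}}\bigg|\sum_{d\mid n}W\Bigl(\frac nX\Bigr)r(n)-\frac{\varrho(d)}{d}\sum_{\substack{b\in\B\\ \gcd(b,d)=1}}\frac{\varphi(b)}{b}I_b\bigg|\ll BX^{1/2-\eps/10}.
\]
\end{theorem}

The second is our main technical result. An integer is \emph{$y$-rough} if it has no prime factor less than $y$.

\begin{theorem}[Trilinear estimate]\label{thm:tri}
Let $\tau,A>0$, and suppose that $KMN\asymp X$ and
\begin{align}\label{eq:ranges}
N\asymp X^{1/2-s},\qquad \eps\leq s\leq\tfrac1{10}-\eps,\qquad X^{1/10+s/2+\eps}\ll K\ll X^{1/5+s-\eps}.
\end{align}
Let $\alpha_k,\beta_m,\lambda_n$ be bounded and supported on $X^\tau$-rough integers $k\asymp K$, $m\asymp M$, $n\asymp N$. Suppose that $\alpha$ is a Dirichlet convolution of indicator functions of the primes in subintervals of $[x_i,2x_i]$, with $x_i\geq X^\tau$. Then
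\[
\sum_{k,m,n}\alpha_k\beta_m\lambda_n\bigl(r(kmn)-r^\sharp(kmn)\bigr)\ll BX^{1/2}L^{-A}.
\]
\end{theorem}

\subsection{Outline of the proof}
After factoring in $\Z[i]$, Theorem \ref{thm:tri} concerns the sum
\[
\sum_{\kappa,z,w}\alpha_\kappa\beta_z\lambda_w\one_\B([w,\kappa z]),\qquad [w,z]:=\Im(\overline wz)=\det(w,z).
\]
The usual treatment, going back to \cite{FI}, applies Cauchy--Schwarz and arrives at congruences $b\omega\equiv b'\pmod\Delta$ with $b,b'\in\B$. These are then counted asymptotically, using the structure of $\B$ or, in \cite{Msparse}, the large sieve. We do not count them asymptotically. Much as in the treatment of the automorphic kernels in \cite{GM}, we use only positivity and a divisor bound for the modulus. This shows that the matrix $T=(\one_\B([v,y]))_{v,y}$ has very few large singular values (Proposition \ref{prop:det}), although it tells us nothing about the singular vectors.

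To make use of this we need a source of multiplicity, in the spirit of Sarnak and Xue \cite{SX}. As $b$ is small, $w$ and $\kappa z$ are almost parallel, and the sum splits over $P\asymp X^{1/2}/H$ narrow sectors. A change of basis $\gamma_j\in\SL_2(\Z)$ turns the $j$-th sector into a box and preserves determinants, so every sector involves \emph{the same} matrix $T$. A large error term would therefore force many of the $P$ pieces of $\alpha*\beta$ to correlate with a single function $\phi$ on $\Z^2$.

In the new coordinates, multiplication by $\kappa$ is an integer matrix $g=\gamma_j^{-1}\kappa\gamma_{j'}$ that changes from sector to sector. A second divisor bound (Proposition \ref{prop:mult}) lets us replace these matrices by all integer matrices of the same size. Finally, the functions $x\mapsto\phi(gx)$ are mostly uncorrelated, unless $\widehat\phi$ has mass near rational points of small order (Proposition \ref{prop:linear}). These major arcs give the main term.

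The ranges of Theorems \ref{thm:typeI} and \ref{thm:tri} just fit together. Following Harman's method \cite{Harman} (cf. also \cite{DFI}), we can then sift up to $X^{1/5}$ with a relative error $O(\eps)$, which is enough to detect primes.

\subsection{Notations}
As in \cite{GM}, $F\precprec G$ stands for $|F|\leq X^{o(1)}G$. Until Section \ref{sec:sieve}, implied constants may depend on $\eps,\eta,\tau,A$ and on the constants in the hypotheses, but exponents written $O(1)$ are absolute. For a sufficiently small absolute constant $c>0$ we set
\begin{align}\label{eq:param}
P=\lceil X^{3/10}\rceil,\qquad Q=X^{\min(\eps,\tau)/100},\qquad U=Q^c,\qquad G=U^{1/2},\qquad Y=G^{c\eta}.
\end{align}

We identify $\Z[i]$ with $\Z^2$, and call a vector primitive if its coordinates are coprime. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. For real $t$, $\|t\|$ is the distance to $\Z$. We write $c_q$ for the Ramanujan sum. For a Dirichlet character $\psi$ of $\Z[i]$, $f(\psi)$ is the least positive integer in its conductor. Let $\mathcal Q$ be the set of points of order at most $Q$ in $(\R/\Z)^2$.

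\section{Technical results}
We need two results from the literature. The first is the large sieve of Fouvry and Iwaniec \cite{FoI}.

\begin{lemma}\label{lem:roots}
For any complex numbers $c_n$,
\[
\sum_{D\leq d<2D}\ \sum_{\nu^2+1\equiv0\,(d)}\Bigl|\sum_{n\leq N_0}c_ne\Bigl(\frac{\nu n}d\Bigr)\Bigr|^2\ll(D+N_0)\sum_{n\leq N_0}|c_n|^2.
\]
\end{lemma}

The second is the prime number theorem given by Coleman's zero-free region of Vinogradov--Korobov type \cite{Coleman}, together with Siegel's theorem.

\begin{lemma}\label{lem:pnt}
Let $\Psi((z))=\psi(z)(z/|z|)^\ell$ be a non-principal Hecke character of $\mathbb Q(i)$ with $f(\psi)\leq L^A$. For $|\ell|,|t|\leq X$ and $X^\tau\leq x\leq X$ we have
$\sum_{\mathrm N\mathfrak p\leq x}\Psi(\mathfrak p)\mathrm N\mathfrak p^{it}\ll xL^{-A}$.
\end{lemma}

The following inequality will be used twice.

\begin{lemma}\label{lem:matrix}
If $TT^*=\mathbf D+\mathbf E$, then for any matrix $\Phi$ of compatible size
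\[
\|T\Phi\|_2^2\leq\|\mathbf D\|\,\|\Phi\|_2^2+\|\mathbf E\|_2\|\Phi^*\Phi\|_2.
\]
\end{lemma}
\begin{proof}
By polar decomposition $T=(TT^*)^{1/2}T_0$ with $\|T_0\|\leq1$. The left-hand side is the trace of $(\mathbf D+\mathbf E)\,T_0\Phi\Phi^*T_0^*$. The matrix $T_0\Phi\Phi^*T_0^*$ is positive semidefinite, with trace at most $\|\Phi\|_2^2$ and Hilbert--Schmidt norm at most $\|\Phi^*\Phi\|_2$.
\end{proof}

\section{Parametrisation of narrow sectors}
\subsection{Reduced bases}
For $1\leq j\leq P$ let $\theta_j=\pi j/P$, and let $\mathcal S_j$ be the set of non-zero $\zeta\in\C$ with $\arg\zeta\in[\theta_j,\theta_j+\pi/P)$ modulo $\pi$. Define a norm by
\[
|\zeta|_j^2=\Re(\zeta e^{-i\theta_j})^2+P^2\Im(\zeta e^{-i\theta_j})^2.
\]
Then $|\zeta|_j\asymp|\zeta|$ whenever $\arg\zeta=\theta_j+O(1/P)$ modulo $\pi$. In this norm $\Z[i]$ has covolume $P$. We fix $\gamma_j\in\SL_2(\Z)$ whose columns $e_1,e_2$ form a reduced basis, so that $e_1$ is a shortest vector and
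\[
|e_1|_j|e_2|_j\asymp P,\qquad|\gamma_jx|_j\asymp|x_1||e_1|_j+|x_2||e_2|_j.
\]
In particular, for any $t>0$,
\begin{align}\label{eq:prim}
\#\{z\text{ primitive}:|z|_j\leq t\}\ll1+t^2/P.
\end{align}
For $Z\geq1$ we call $j$ \emph{$Z$-regular} if $|e_1|_j\geq\sqrt P/Z$. In that case
\begin{align}\label{eq:reg}
Z^{-1}\sqrt P\,|x|\ll|\gamma_jx|_j\ll Z\sqrt P\,|x|.
\end{align}

\begin{lemma}\label{lem:reg}
All but $O(P/Z^2)$ indices $j$ are $Z$-regular. A given matrix equals $\gamma_j$ for $O(Z^2)$ of the $Z$-regular indices.
\end{lemma}
\begin{proof}
If $0<|z|_j<\sqrt P/Z$, then $|z|<\sqrt P/Z$ and $|\sin(\arg z-\theta_j)|<1/(Z\sqrt P|z|)$. For a given $z\in\Z[i]$ this allows $O(\sqrt P/(Z|z|))$ indices $j$, and we sum over $z$.

If $j$ is $Z$-regular, both columns of $\gamma_j$ have components $O(Z/\sqrt P)$ orthogonal to $e^{i\theta_j}$. As $\det\gamma_j=1$, the longer column has length $\gg\sqrt P/Z$. Its argument is therefore $\theta_j+O(Z^2/P)$ modulo $\pi$.
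\end{proof}

\subsection{A mean value estimate}
For coefficients $c_z$ on $\Z[i]$ write
\[
\widetilde c(\psi,\ell,t)=\sum_zc_z\psi(z)(z/|z|)^\ell|z|^{it}.
\]

\begin{lemma}\label{lem:mvt}
Let $N_0\geq PQ^{20}$, and let $c_z$ be bounded and supported on primitive $z$ with $|z|^2\asymp N_0$. Then, summing over primitive characters,
\[
\sum_{f(\psi)\leq Q}\ \sum_{|\ell|\leq PQ^2}\int_{-Q^2}^{Q^2}|\widetilde c(\psi,\ell,t)|^2\d t\ll N_0^2.
\]
\end{lemma}
\begin{proof}
Let $\mathcal C(\theta,u)$ be the region $|\arg z-\theta|\leq1/(PQ^2)$, $|\log|z|-u|\leq1/Q^2$. We apply Plancherel's theorem in $(\theta,u)$, as in Gallagher's lemma. We then pass by Gauss sums from primitive characters to additive characters of the same conductor, which have order $f(\psi)$. This bounds the left-hand side by
\[
\ll P^2Q^8\iint\sum_{\xi\in\mathcal Q}\Bigl|\sum_{z\in\mathcal C(\theta,u)}c_ze(\xi\cdot z)\Bigr|^2\d\theta\d u.
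\]
Let $e^{i\theta}\in\mathcal S_j$. The $\theta$ for which $j$ is not $Q^6$-regular have measure $O(Q^{-12})$. By \eqref{eq:prim} and $|\mathcal Q|\leq Q^3$, they contribute $O(N_0^2/Q)$.

For the other $\theta$ substitute $z=\gamma_jx$, which permutes $\mathcal Q$. The diameter of $\mathcal C(\theta,u)$ in $|\cdot|_j$ is $O(\sqrt{N_0}/Q^2)$. Hence $x$ lies in a rectangle of area $O(N_0/(PQ^4))$ with both sides $\gg Q^2$. The classical large sieve in each coordinate bounds the sum over $\xi$ by $\ll N_0(PQ^4)^{-1}\sum_{z\in\mathcal C(\theta,u)}|c_z|^2$. The integral of this is $O(N_0^2/(P^2Q^8))$.
\end{proof}

\section{Upper bounds for kernels}
In this section $K,M,N$ are as in Theorem \ref{thm:tri}. Inside a sector, the coordinates of $w$, $\kappa z$, and $z$ have the respective sizes
\[
V=(N/P)^{1/2},\qquad R=(KM/P)^{1/2},\qquad S=(M/P)^{1/2}.
\]
We have $VR\asymp H$ and $R=S\sqrt K$, and \eqref{eq:ranges} gives
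\begin{align}\label{eq:sizes}
X^{1/20}\ll V\ll B,\qquad X^\eps\ll\frac RV\ll BX^{-\eps/2},\qquad X^\eps R\ll K\ll X^{-\eps}P,\qquad S^2\gg X^\eps.
\end{align}

\subsection{The determinant kernel}
We begin with a counting lemma.

\begin{lemma}\label{lem:count}
Let $\Lambda\subseteq\Z^2$ be a lattice of index $\ell$, let $h\neq0$, and let $1\leq A_1,A_2\leq X$. The number of $2\times2$ matrices of determinant $h$ with both rows in $\Lambda\cap([-A_1,A_1]\times[-A_2,A_2])$ is $\precprec A_1A_2/\ell$.
\end{lemma}
\begin{proof}
Take a basis of $\Lambda$ that is reduced with respect to the rectangle. We have to count solutions of $x_1x_2'-x_2x_1'=\pm h/\ell$ with $|x_i|,|x_i'|\leq C_i$, where $C_1C_2\asymp A_1A_2/\ell$. There are none unless $C_1,C_2\geq1$. One of the two products is non-zero. We choose the factors of the other in $O(C_1C_2)$ ways and use the divisor bound.
\end{proof}

Let $\mathcal V_0$ be the set of primitive $v\in\Z^2$ with $V/Y^2\leq|v|\leq VY^2$.

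\begin{proposition}\label{prop:det}
There is a set $\mathcal V\subseteq\mathcal V_0$ with $|\mathcal V_0\setminus\mathcal V|\ll V^2/Y$ such that the matrix
\[
T=\bigl(\one_\B([v,y])\bigr)_{v\in\mathcal V,\ y\in\Z^2,\ |y|\leq RY^2}
\]
satisfies $TT^*=\mathbf D+\mathbf E$ with $\|\mathbf D\|\ll G^{-\eta/2}B^2$ and $\|\mathbf E\|_2\ll Y^{O(1)}GB^2$.
\end{proposition}
\begin{proof}
Consider triples $(v,v',y)$ with $v,v'\in\mathcal V_0$ and $|y|\leq RY^2$, such that $b=[v,y]$ and $b'=[v',y]$ lie in $\B$. With $\Delta=[v,v']$ we have
\begin{align}\label{eq:cramer}
bv'=b'v+\Delta y,\qquad|\Delta|\leq Y^4V^2.
\end{align}

\subsubsection{Diagonal}
If $\Delta=0$, then $v=v'$. For given $v$ and $b$ there are $O(Y^4R/V)$ choices of $y$. By \eqref{eq:sizes} the diagonal entries are $O(Y^4B^2X^{-\eps/2})$.

\subsubsection{Pseudo-diagonal}
Call a triple with $\Delta\neq0$ degenerate if $|\Delta|\leq V^2/G$ or $\gcd(b,b')>G$. For given $b,b',\Delta$, the triple is determined by the matrix with columns $v,y$. This has determinant $b$, and by \eqref{eq:cramer} its rows lie in the lattice $b'x_1+\Delta x_2\equiv0\pmod b$, of index $b/\gcd(b,b',\Delta)$. Lemma \ref{lem:count} gives $\ll Y^{O(1)}\gcd(b,\Delta)$ triples. So for given $b,b'$ there are $\ll Y^{O(1)}\Delta_0$ triples with $0<|\Delta|\leq\Delta_0$.

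By \eqref{eq:spread} and the divisor bound, $\precprec G^{-\eta}B^2$ pairs have $\gcd(b,b')>G$. Hence there are $\ll Y^{O(1)}G^{-\eta}B^2V^2$ degenerate triples. Let $\mathcal V$ consist of the $v$ that begin at most $G^{-\eta/2}B^2$ of them. We have removed $\ll Y^{O(1)}G^{-\eta/2}V^2\leq V^2/Y$ vectors. Let $\mathbf D$ count the diagonal and the degenerate triples with $v,v'\in\mathcal V$. It is symmetric and non-negative, so its norm is at most its largest row sum, which is $O(G^{-\eta/2}B^2)$.

\subsubsection{Off-diagonal}
Let $\mathbf E$ count the remaining triples. As $v$ is primitive, $v'\equiv\omega v\pmod\Delta$ for a unique $\omega$ modulo $\Delta$. By \eqref{eq:cramer},
\[
\mathbf E(v,v')\leq E(\Delta,\omega):=\#\{b,b'\in\B:\gcd(b,b')\leq G,\ b\omega\equiv b'\ (\mathrm{mod}\ \Delta)\}.
\]
By Lemma \ref{lem:count}, each $(\Delta,\omega)$ with $|\Delta|>V^2/G$ comes from $\ll Y^{O(1)}G$ pairs $(v,v')$. In $\sum_\omega E(\Delta,\omega)^2$, a quadruple $b_1,b_1',b_2,b_2'$ can occur only if $\Delta\mid b_1b_2'-b_1'b_2$. It occurs at most $\gcd(b_1,\Delta)$ times, and this number divides $b_1'$, so it is at most $G$. The difference $b_1b_2'-b_1'b_2$ vanishes for $\precprec B^2$ quadruples, and otherwise the divisor bound applies to $\Delta$. Thus
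\[
\|\mathbf E\|_2^2\ll Y^{O(1)}G^2(V^2B^2+B^4)\ll Y^{O(1)}G^2B^4.\qedhere
\]
\end{proof}

\subsection{Multiplication between sectors}
Let $\kappa$ run over primitive Gaussian integers with odd norm $\asymp K$. For a large constant $C$, call $(j,j',\kappa)$ \emph{aligned} if $\theta_{j'}+\arg\kappa$ is within $C/P$ of $\theta_j$ modulo $\pi$. Given $j'$ and $\kappa$, there are $O(1)$ such $j$. We view $\kappa$ as the matrix of multiplication by $\kappa$.

\begin{proposition}\label{prop:mult}
Let $c_{j,\kappa}$ be bounded. For $U$-regular $j'$ and $g\in\mathrm M_2(\Z)$ put
\[
J(j',g)=\sum_{\substack{(j,j',\kappa)\ \mathrm{aligned}\\ j\ Y\text{-}\mathrm{regular}}}c_{j,\kappa}\,\one\{g=\gamma_j^{-1}\kappa\gamma_{j'}\},
\]
where the sum is over $j$ and $\kappa$. Then $J$ is supported on $\|g\|\leq U^2\sqrt K$, and $JJ^*=\mathbf D+\mathbf E$ with $\|\mathbf D\|\precprec U^2K$ and $\|\mathbf E\|_2\precprec P$.
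\end{proposition}
\begin{proof}
Alignment gives $|\kappa\zeta|_j\ll\sqrt K|\zeta|_{j'}$ for all $\zeta$, so $\|g\|\ll YU\sqrt K$ by \eqref{eq:reg}. Since $\det g=|\kappa|^2$, for each $j'$ and $k$ we have
\begin{align}\label{eq:Jrow}
\sum_{\det g=k}|J(j',g)|\precprec1.
\end{align}
In particular the entries of $JJ^*$ are $\precprec K$. For a pair $(j',j'')$ write $\sigma=\gamma_{j'}\gamma_{j''}^{-1}$. Let $\mathbf D$ consist of the entries for which $\sigma$ is multiplication by a unit. By Lemma \ref{lem:reg} there are $O(U^2)$ of these in each row and column, which gives the bound for $\mathbf D$.

It remains to show that the other entries are $\precprec1$. Every element of $\SL_2(\Z)$ acts as $\sigma\zeta=\sigma_1\zeta+\sigma_2\overline\zeta$, with $2\sigma_1,2\sigma_2\in\Z[i]$ and $|\sigma_1|^2-|\sigma_2|^2=1$. If $\sigma$ is not a unit, then $\sigma_1\sigma_2\neq0$. Suppose that the rows $j'$ and $j''$ share a matrix $g$ of determinant $k$, coming from $\kappa$ and $\kappa'$. Then $\kappa\sigma\kappa'^{-1}\in\SL_2(\Z)$, so that
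\[
2\sigma_1\kappa/\kappa'\in\Z[i]\qquad\text{and}\qquad2\sigma_2\kappa/\overline{\kappa'}\in\Z[i].
\]
If $p^e\parallel k$, then $\kappa$ is coprime to some prime $\varpi$ above $p$, and $\varpi^e$ divides either $\kappa'$ or $\overline{\kappa'}$. Hence $\varpi^e\mid4\sigma_1\sigma_2$. So $k$ divides the non-zero integer $|4\sigma_1\sigma_2|^2\leq X^{O(1)}$, and we conclude by \eqref{eq:Jrow} and the divisor bound.
\end{proof}

\subsection{General linear maps}
Let $\mathfrak M$ be the set of $\xi\in(\R/\Z)^2$ within distance $Q/R$ of $\mathcal Q$.

\begin{proposition}\label{prop:linear}
Let $\phi\in\ell^2(\Z^2)$ have norm at most $1$, and suppose that $\widehat\phi$ vanishes on $\mathfrak M$. Let $\Phi=(\phi(gx))_{g,x}$, where $g\in\mathrm M_2(\Z)$ has $\|g\|\leq U^2\sqrt K$ and $x$ is primitive with $S/U^2\leq|x|\leq SU^2$. Then
\[
\|\Phi\|_2^2\ll U^{O(1)}K,\qquad\|\Phi^*\Phi\|_2\ll U^{O(1)}KQ^{-1/4}.
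\]
\end{proposition}
\begin{proof}
Put $Z=U^2\sqrt K$ and $\iota=SU^2/Z=R/K\ll X^{-\eps}$. Let $F\geq0$ be a Schwartz function on $\R^2$ which is at least $1$ on the unit disc, and whose Fourier transform is supported in that disc. With $g_1,g_2$ the rows of $g$, let
\[
\mathbf C(x,x')=\sum_{g\in\mathrm M_2(\Z)}F(g_1/Z)F(g_2/Z)\overline{\phi(gx)}\phi(gx').
\]
Since $\mathbf C-\Phi^*\Phi$ is positive semidefinite, it is enough to bound $\operatorname{tr}\mathbf C$ and $\|\mathbf C\|_2$. Fourier inversion and Poisson summation in $g_1,g_2$ give
\[
\mathbf C(x,x')\ll Z^4\iint|\widehat\phi(\xi)\widehat\phi(\xi')|\prod_{i=1,2}\one\bigl\{\operatorname{dist}(\xi_ix-\xi_i'x',\Z^2)\leq1/Z\bigr\}\d\xi\d\xi'.
\]
Let $\Delta=[x,x']$. Taking determinants with $x'$ and with $x$, we see that $\|\Delta\xi_i\|,\|\Delta\xi_i'\|\leq\iota$ on the support of the integrand.

For a fixed $\xi_i$, let $t$ be the difference of two admissible values of $\xi_i'$. Then $|tx'-n|\leq2/Z$ for some $n\in\Z^2$. So $|[n,x']|\leq2\iota<1$, and $n$ is an integer multiple of $x'$. Hence the admissible $\xi_i'$ have measure $O(1/(Z|x'|))$, and symmetrically for $\xi_i$. Schur's test now gives
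\[
\mathbf C(x,x')\ll\frac{Z^2}{|x||x'|}\,E(\Delta),\qquad E(\Delta):=\int_{\|\Delta\xi_1\|,\|\Delta\xi_2\|\leq\iota}|\widehat\phi(\xi)|^2\d\xi\leq1.
\]
The bound for the trace follows. Each $\Delta$ comes from $\ll U^{O(1)}S^2$ pairs $(x,x')$, so with $\Delta_0=U^4S^2$ we get
\[
\|\mathbf C\|_2^2\ll U^{O(1)}\frac{K^2}{\Delta_0}\sum_{|\Delta|\leq\Delta_0}E(\Delta).
\]

It remains to show that for $\xi\notin\mathfrak M$ only $O(\Delta_0Q^{-1/2})$ of these $\Delta$ satisfy $\|\Delta\xi_1\|,\|\Delta\xi_2\|\leq\iota$. By Dirichlet's theorem each coordinate has the form $a/q+\theta$ with $\gcd(a,q)=1$, $q\leq\Delta_0$, and $|\theta|\leq1/(q\Delta_0)$. As $\xi\notin\mathfrak M$, one of the coordinates has $q>Q^{1/2}$ or $|\theta|>Q^{1/2}/R$. For this coordinate $\|\Delta a/q\|\leq\iota+1/q$, which puts $\Delta$ in $O(1+q\iota)$ classes modulo $q$. Within each class, $\Delta\theta$ lies in $O(1)$ intervals of length $2\iota$. So the number of $\Delta$ is
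\[
\ll(1+q\iota)\Bigl(1+\min\Bigl\{\frac{\Delta_0}q,\frac\iota{q|\theta|}\Bigr\}\Bigr)\ll1+\iota\Delta_0+\min\Bigl\{\frac{\Delta_0}q,\frac\iota{|\theta|}\Bigr\}\ll\Delta_0Q^{-1/2},
\]
where we used $\iota R=S^2\gg X^\eps$.
\end{proof}

\section{Proof of Theorem \ref{thm:typeI}}
If $\gcd(a,b)=1$ and $d\mid a^2+b^2$, then $\gcd(b,d)=1$. We keep the last condition, expand the first with the M\"obius function, and apply Poisson summation in $a$. The sum over $n$ becomes
\[
\sum_{\substack{b\in\B\\ \gcd(b,d)=1}}\sum_{\ell\mid b}\frac{\mu(\ell)}{\ell d}\sum_{\nu^2+1\equiv0\,(d)}\sum_{h\in\Z}e\Bigl(\frac{\nu hb/\ell}{d}\Bigr)\int_\R W\Bigl(\frac{t^2+b^2}X\Bigr)e\Bigl(-\frac{ht}{\ell d}\Bigr)\d t.
\]
The term $h=0$ is the main term. We split the rest into dyadic ranges $d\asymp D$ and $\pm h\asymp H_1$, where by partial integration we may assume $H_1\precprec\ell DX^{-1/2}$. The substitution $t=u/|h|$ separates $d$ from $h$ and $b$, with $u\ll H_1X^{1/2}$. We also expand $\gcd(b,d)=1$ as a sum over common divisors $f$. For fixed $\ell$ and $f$ we are left with
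\[
\frac{X^{1/2}}{\ell D}\sum_{\substack{d\asymp D\\ f\mid d}}\sum_{\nu^2+1\equiv0\,(d)}\Bigl|\sum_{h\asymp H_1}\sum_{\substack{b\in\B\\ \ell\mid b,\ f\mid b}}c_{h,b}\,e\Bigl(\frac{\nu hb/\ell}d\Bigr)\Bigr|
\]
for some bounded $c_{h,b}$. Let $B_{\ell,f}$ be the number of $b$ in this sum. As $hb/\ell\leq D$, Cauchy--Schwarz, Lemma \ref{lem:roots}, and the divisor bound give
\[
\precprec\frac{X^{1/2}}{\ell D}\Bigl(\frac Df\Bigr)^{1/2}(DH_1B_{\ell,f})^{1/2}\precprec X^{1/4}D^{1/2}\Bigl(\frac{B_{\ell,f}}{\ell f}\Bigr)^{1/2}.
\]
Since $\sum_{\ell,f}B_{\ell,f}\precprec B$, the total is $\precprec X^{1/4}(DB)^{1/2}\ll BX^{1/2-3\eps/20}$. \qed

\section{Proof of Theorem \ref{thm:tri}}
For primitive $\kappa$ put $\alpha_\kappa=\alpha_{|\kappa|^2}$, and let $\alpha_\kappa=0$ otherwise. Define $\beta_z$ and $\lambda_w$ in the same way. We will show that
\begin{align}\label{eq:goal}
\mathcal T:=\sum_{\kappa,z,w}\alpha_\kappa\beta_z\lambda_w\one_\B([w,\kappa z])=\mathcal T^\sharp+O(BX^{1/2}L^{-A}),\qquad\mathcal T^\sharp:=\frac{\Sg}4\sum_{\kappa,z,w}\frac{\alpha_\kappa\beta_z\lambda_w}{|\kappa zw|}.
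\end{align}
This implies the theorem. Indeed, a primitive $a+ib$ of norm $kmn$ has exactly $16$ factorisations $\kappa z\overline w$ with norms $k,m,n$. An imprimitive product is divisible by a prime $p\geq X^\tau$ dividing $b$, and such products contribute $O(BX^{1/2-\tau})$. In the main term, there are $4\varrho(k)$ primitive elements of norm $k$, and $\varrho(k)\varrho(m)\varrho(n)=\varrho(kmn)$ for all but $O(X^{1-\tau})$ triples.

\subsection{Splitting into sectors}
We discard those $w\in\mathcal S_j$ for which $j$ is not $Y$-regular or $\gamma_j^{-1}w\notin\mathcal V$. By \eqref{eq:prim}, \eqref{eq:reg}, Lemma \ref{lem:reg}, and Proposition \ref{prop:det}, there are $O(N/Y)$ of them. For given $w$ and $b$, the equation $[w,\kappa z]=b$ leaves $O(\sqrt{KM/N})$ choices for the product $\kappa z$. So $\mathcal T$ and $\mathcal T^\sharp$ change by $\precprec BX^{1/2}/Y$. From now on $\lambda_w=0$ for the discarded $w$, and $j$ is always $Y$-regular.

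For $v\in\mathcal V$ and $y\in\Z^2$ define
\[
\lambda_j(v)=\lambda_{\gamma_jv}\one_{\mathcal S_j}(\gamma_jv),\qquad F_j(y)=\sum_{\substack{j',\kappa\\ (j,j',\kappa)\ \mathrm{aligned}}}\ \sum_{\substack{z\in\mathcal S_{j'}\\ \kappa z=\gamma_jy}}\alpha_\kappa\beta_z.
\]
Then $F_j$ is supported on $|y|\ll YR$, and the divisor bound gives
\begin{align}\label{eq:F}
\|F_j\|_2\precprec YR,\qquad\sum_j\|F_j\|_2^2\precprec KM.
\end{align}
If $w\in\mathcal S_j$, $z\in\mathcal S_{j'}$, and $|[w,\kappa z]|\leq3H$, then $(j,j',\kappa)$ is aligned. Since $\det\gamma_j=1$, it follows that
\[
\mathcal T=\sum_j\sum_{v\in\mathcal V}\lambda_j(v)\,(TF_j)(v).
\]

Let $\Omega:\R\to[0,1]$ be even and smooth, equal to $1$ on $[-1,1]$, and supported on $[-2,2]$. Let $\Pi$ be the Fourier multiplier on $\Z^2$ with symbol
\[
\mathrm m(\xi)=\sum_{\xi_0\in\mathcal Q}\Omega\bigl(\operatorname{dist}(\xi,\xi_0)R/Q\bigr).
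\]
The summands have disjoint supports, so $0\leq\mathrm m\leq1$, and $\mathrm m=1$ on $\mathfrak M$. We split $\mathcal T=\mathcal T_{\mathrm{maj}}+\mathcal T_{\mathrm{min}}$ according to $F_j=\Pi F_j+(1-\Pi)F_j$.

\subsection{Minor arc contribution}
Let $\mathbf F$ be the matrix whose columns are the functions $(1-\Pi)F_j$, restricted to $|y|\leq RY^2$. We claim that
\begin{align}\label{eq:op}
\|\mathbf F\|^2\precprec KM/U^2.
\end{align}
By duality it suffices to prove this bound for $\sum_j|\sum_yF_j(y)\phi(y)|^2$, with $\phi$ as in Proposition \ref{prop:linear}.

Write $F_j=F_j'+F_j''$, where $F_j'$ contains the terms with $U$-regular $j'$. By \eqref{eq:prim} and Lemma \ref{lem:reg}, the other sectors contain $O(M/U^2)$ of the $z$. Hence $\sum_j\|F_j''\|_2^2\precprec KM/U^2$, which is acceptable.

For suitable $c_j$ of modulus one, take $c_{j,\kappa}=c_j\alpha_\kappa$ in Proposition \ref{prop:mult}. Writing $z=\gamma_{j'}x$, we have
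\[
\sum_j\Bigl|\sum_yF_j'(y)\phi(y)\Bigr|=\sum_{j',x}\beta_{\gamma_{j'}x}\one_{\mathcal S_{j'}}(\gamma_{j'}x)\,(J\Phi)(j',x)\ll M^{1/2}\|J\Phi\|_2.
\]
Here $x$ is in the range of Proposition \ref{prop:linear} by \eqref{eq:reg}. Lemma \ref{lem:matrix}, Propositions \ref{prop:mult} and \ref{prop:linear}, and \eqref{eq:sizes} give
\[
\|J\Phi\|_2^2\ll U^{O(1)}(K^2+PKQ^{-1/4})\ll U^{O(1)}PKQ^{-1/4}.
\]
The sum over $j$ is therefore $\ll U^{O(1)}PRQ^{-1/8}$, and each of its terms is $\precprec YR$ as in \eqref{eq:F}. So the sum of their squares is $\ll U^{O(1)}KMQ^{-1/8}$. This proves \eqref{eq:op} if $c$ is small enough in \eqref{eq:param}.

We now use Lemma \ref{lem:matrix} again, with Proposition \ref{prop:det} and $\|\mathbf F^*\mathbf F\|_2\leq\|\mathbf F\|\,\|\mathbf F\|_2$. By \eqref{eq:F} and \eqref{eq:op},
\[
|\mathcal T_{\mathrm{min}}|^2\ll N\|T\mathbf F\|_2^2\ll Y^{O(1)}B^2X\bigl(G^{-\eta/2}+G/U\bigr)\ll B^2X/Y.
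\]

\subsection{Major arc contribution}
The kernel of $\Pi$ is even and decays rapidly beyond distance $R/Q$. With a negligible error we may therefore drop the condition $|y|\leq RY^2$, and then move $\Pi$ onto the function
\[
y\mapsto\one\{[v,y]=b\}=\int_0^1e\bigl(t(v^\perp\cdot y-b)\bigr)\d t,\qquad v^\perp=(-v_2,v_1).
\]
This inserts the factor $\mathrm m(tv^\perp)$ in the integral. Suppose that $|tv^\perp-\xi_0|\leq2Q/R$ for some $\xi_0\in\mathbb Q^2$ with denominator at most $Q$. Then $|\xi_0\cdot v|\leq2Q|v|/R<1/Q$ by \eqref{eq:sizes}, so $\xi_0\cdot v=0$. As $v$ is primitive, the points in question are exactly $\xi_0=(a/q)v^\perp$ with $\gcd(a,q)=1$ and $q\leq Q$. The integral thus equals $\Theta_{\Omega,h}([v,y]-b)$, where $h=|v|R/Q$ and
\[
\Theta_{\Omega,h}(n):=\Omega_h(n)\sum_{q\leq Q}c_q(n),\qquad\Omega_h(u):=\int_\R\Omega(ht)e(tu)\d t.
\]
Here $h=h(w)$ depends only on $w=\gamma_jv$, and
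\begin{align}\label{eq:h}
HQ^{-3/2}\leq h\leq HQ^{-1/2}.
\end{align}
Terms with $|[v,y]|>3H$ are negligible, so we may also drop the alignment condition. We get
\begin{align}\label{eq:maj}
\mathcal T_{\mathrm{maj}}=\sum_{b\in\B}\sum_{\kappa,z,w}\alpha_\kappa\beta_z\lambda_w\Theta_{\Omega,h(w)}([w,\kappa z]-b)+O(1).
\end{align}

\begin{lemma}\label{lem:model}
Let $\Omega\in C_c^\infty(\R)$ be fixed and let $h$ satisfy \eqref{eq:h}. Let $\lambda_w$ be any bounded coefficients supported on primitive $w$ with $X^\tau$-rough norm $\asymp N$. Then
\[
\sum_{b\in\B}\sum_{\kappa,z,w}\alpha_\kappa\beta_z\lambda_w\Theta_{\Omega,h}([w,\kappa z]-b)=\Omega(0)\mathcal T^\sharp+O(BX^{1/2}L^{-A}).
\]
\end{lemma}
\begin{proof}
Put $\zeta=\kappa z\overline w$. It is coprime to every $q\leq Q$, so we can expand in characters modulo $q\Z[i]$. Collecting those induced by the same primitive character gives
\[
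\sum_{q\leq Q}c_q(\Im\zeta-b)=\sum_{f(\psi)\leq Q}C_b(\psi)\psi(\zeta).
\]
With $f=f(\psi)$, and with sums over reduced classes of $\Z[i]$ and of $\Z$ respectively,
\[
C_b(\psi)=\sum_{\substack{q\leq Q\\ f\mid q}}\frac1{\varphi_{\Z[i]}(q)}\Bigl(\sum_{\zeta'\,(q)}\overline\psi(\zeta')e(\Im\zeta'/q)\Bigr)\Bigl(\sum_{a\,(q)}\psi(a)e(-ab/q)\Bigr).
\]
The first Gauss sum is bounded by the square root of the norm of the conductor, and hence by $f$. The modulus of the second depends on $b$ only through $\gcd(b,q)$, so it is at most $(q\gcd(b,q))^{1/2}$ by Parseval. Therefore $C_b(\psi)\ll L^2(\gcd(b,f)/f)^{1/2}$, and \eqref{eq:spread} gives
\begin{align}\label{eq:Cb}
\sum_{b\in\B}|C_b(\psi)|\ll L^{2+1/\eta}Bf^{-\eta/2}.
\end{align}
For the trivial character, completing the sum and comparing Euler factors gives
\begin{align}\label{eq:C1}
C_b(1)=\sum_{q\leq Q}\frac{\mu_{\Z[i]}(q)c_q(b)}{\varphi_{\Z[i]}(q)}=\frac\pi4\Sg(b)+O(Q^{-1/2}).
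\end{align}

Next we multiply $\Omega_h(\Im\zeta-b)$ by a redundant smooth cutoff to $|\zeta|^2\asymp X$, and expand the product in the functions $(\zeta/|\zeta|)^\ell|\zeta|^{it}$. Since $\int|\Omega_h|\ll1$, the coefficients are $O(X^{-1/2})$. By \eqref{eq:h} and partial integration, they are negligible unless $|\ell|\leq PQ^2$ and $|t|\leq Q^2$. The terms with $\ell=0$ make up the angular average
\[
\frac1{2\pi}\int_0^{2\pi}\Omega_h(|\zeta|\sin\theta-b)\d\theta=\frac{\Omega(0)+O(P^{-2})}{\pi|\zeta|}.
\]
With \eqref{eq:C1}, the terms with $(\psi,\ell)=(1,0)$ thus give $\Omega(0)\mathcal T^\sharp$ and an acceptable error.

For the other terms we apply Cauchy--Schwarz and Lemma \ref{lem:mvt} to the sums over $z$ and $\overline w$, as $M,N\geq PQ^{20}$. They contribute
\[
\ll X^{-1/2}MN\sup_{(\psi,\ell)\neq(1,0),\ t}|\widetilde\alpha(\psi,\ell,t)|\sum_{b\in\B}|C_b(\psi)|.
\]
If $f(\psi)$ exceeds a large power of $L$, we use \eqref{eq:Cb} and $\widetilde\alpha\ll K$. Otherwise note that $\widetilde\alpha$ vanishes unless $\psi(\kappa)(\kappa/|\kappa|)^\ell$ is trivial on the units, and in that case this is a non-principal Hecke character. Apart from an error $O(KX^{-\tau})$ from repeated primes, $\widetilde\alpha$ factors into sums over prime ideals. Lemma \ref{lem:pnt} then saves any power of $L$.
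\end{proof}

To remove the dependence of $h$ on $w$ in \eqref{eq:maj}, put $h_0=HQ^{-3/2}$ and $\Omega^*(t)=t\Omega'(t)$. Then
\[
\Theta_{\Omega,h(w)}=\Theta_{\Omega,h_0}+\int_{h_0}^{Qh_0}\one\{h<h(w)\}\,\Theta_{\Omega^*,h}\,\frac{\mathrm dh}h.
\]
We absorb the indicator function into $\lambda_w$ and apply Lemma \ref{lem:model}. Since $\Omega(0)=1$ and $\Omega^*(0)=0$, we obtain \eqref{eq:goal}. \qed

\section{Proof of Theorem \ref{thm:main} and Corollaries \ref{cor:exc} and \ref{cor:ex}}\label{sec:sieve}
In the sieve argument implied constants are absolute unless indicated, while $o(1)$ may depend on $\eps,\eta,\tau$. Let $\tau\leq\eps/10$, $y=X^\tau$, and $z=X^{1/5}$. Let $\RR(n,y)$ be the indicator function of the $y$-rough integers. For an arithmetic function $F$ put
\[
\Sigma(F)=\sum_nW\Bigl(\frac nX\Bigr)r(n)F(n),\qquad\mathcal X=\frac{\Sg X^{1/2}}L\int W(u)\frac{\mathrm du}{\sqrt u},
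\]
and define $\Sigma^\sharp(F)$ in the same way with $r^\sharp$. On $[X,2X]$ the indicator function of the primes is at least
\begin{align}\label{eq:minorant}
F^-(n):=\RR(n,z)-\sum_{\substack{z\leq p\leq\sqrt{2X}\\ p\mid n}}\RR(n/p,z).
\end{align}

\subsection{The main term}
We have $F^-(n)\geq1-k$ if $n$ is $z$-rough with $k$ prime factors. Since $\varrho(p)$ has mean $1$, the prime number theorem modulo $4$ gives $\Sigma^\sharp(F^-)\geq(1-2E_3(5)-3E_4(5)-o(1))\mathcal X$, where
\[
E_3(u)=\int_2^{u-1}\frac{\log(t-1)}t\d t,\qquad E_4(5)=\int_3^4\frac{E_3(t)}t\d t.
\]
The first integrand is concave on $[2,4]$, so $E_3(5)\leq\frac{\log1.5}{2.5}+\frac{\log2.5}{3.5}<0.424$. Also $E_3(t)\leq(t-3)^2/4$, so $E_4(5)\leq1/36$. For large $X$ we get
\begin{align}\label{eq:positive}
\Sigma^\sharp(F^-)\geq\mathcal X/15.
\end{align}

\subsection{Buchstab's identity}
Write the terms of \eqref{eq:minorant} as $\pm\RR(n/d_0,p_0)$, where $p_0=z$ and $d_0$ is $1$ or $p$. For primes $p_0>p_1>\dots>p_t\geq y$ put $d_t=d_0p_1\cdots p_t=X^{u_t}$. It is understood that $\RR$ vanishes at non-integers. We have
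\begin{align}\label{eq:buchstab}
\RR(n/d_t,p_t)=\RR(n/d_t,y)-\sum_{y\leq p_{t+1}<p_t}\RR(n/d_{t+1},p_{t+1}).
\end{align}
Call the tuple $(d_0,p_1,\dots,p_t)$ \emph{exceptional} if $p_t\geq X^{1/11}$ and
\[
|u_t-\tfrac12|\leq4\eps,\qquad\text{or}\qquad|u_t-\tfrac35|\leq4\eps,\qquad\text{or}\qquad t\geq2\text{ and }p_{t-1}\leq p_tX^{3\eps}.
\]
Call it \emph{terminal} if it is not exceptional and $u_t>3/5-\eps$. We apply \eqref{eq:buchstab} repeatedly, stopping at the first exceptional or terminal tuple. This gives
\[
F^-=F_{\mathrm I}+F_{\mathrm{exc}}+F_{\mathrm{ter}},\qquad F_{\mathrm I}(n)=\sum_{d\leq X^{3/5-\eps}}c_d\RR(n/d,y),
\]
where $|c_d|\leq\RR(d,y)$.

\subsubsection{Type I terms}
We apply the fundamental lemma \cite[Lemma 6.3]{IK} with level $X^{\eps/2}$. The sieve weights do not depend on $b$, so Theorem \ref{thm:typeI} bounds the remainders. The main term for $\RR(n/d,y)$ is
\[
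\bigl(1+O(e^{-\eps/(2\tau)})\bigr)\frac{\varrho(d)}d\sum_{\substack{b\in\B\\ \gcd(b,d)=1}}\frac{\varphi(b)}bI_b\prod_{\substack{p<y\\ p\nmid b}}\Bigl(1-\frac{\varrho(p)}p\Bigr).
\]
As $d$ is $y$-rough, the condition $\gcd(b,d)=1$ can be dropped with a total error $o(\mathcal X)$. By Mertens' theorem we are left with
\[
\bigl(1+O(e^{-\eps/(2\tau)})+o(1)\bigr)\frac{e^{-\gamma}}\tau\frac{\varrho(d)}d\mathcal X.
\]
The same formula holds for $r^\sharp$ by the prime number theorem modulo $4$, because $n/d\geq X^{2/5}$ and Buchstab's function is $e^{-\gamma}+O(e^{-u})$. The sum of $\varrho(d)/d$ over $y$-rough $d\leq X$ is $O(1/\tau)$. Hence
\begin{align}\label{eq:FI}
\Sigma(F_{\mathrm I})-\Sigma^\sharp(F_{\mathrm I})\ll\bigl(\tau^{-2}e^{-\eps/(2\tau)}+o(1)\bigr)\mathcal X.
\end{align}

\subsubsection{Exceptional terms}
The function $F_{\mathrm{exc}}$ is $O(1)$ and is supported on $X^{1/11}$-rough $n$. Each such $n$ has a divisor $d$ for which $\log d/L$ is within $5\eps$ of $1/2$ or $2/5$, or a divisor $d=pp'\leq X^{2/5}$ with $p\leq p'\leq pX^{3\eps}$. The sum of $\varrho(d)/d$ over the $X^{1/11}$-rough $d$ of these forms is $O(\eps)$. For each $d$ we use the upper bound sieve as above, with sifting range $X^{1/50}$ and level $X^{1/25}$. This gives
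\begin{align}\label{eq:Fexc}
\Sigma(|F_{\mathrm{exc}}|)+\Sigma^\sharp(|F_{\mathrm{exc}}|)\ll\eps\mathcal X.
\end{align}

\subsubsection{Terminal terms}
We show that every $n$ counted by a terminal tuple factors in the ranges \eqref{eq:ranges}. No initial segment of the tuple is exceptional. Let $i$ be the first index with $u_i\geq2/5+\eps$, so that $u_i<3/5+\eps$. If $u_i\geq1/2-4\eps$, then $p_i\geq X^{1/10-5\eps}\geq X^{1/11}$. Only the following two cases are therefore possible.

Suppose that $1/2+4\eps<u_i<3/5-4\eps$, so that $i\geq1$. Take $s=u_i-1/2$, $N=n/d_i$, and $K=p_i$. Then
\[
X^{1/10+s/2+\eps}<X^{1/10+s-\eps}<K<X^{1/5},
\]
as required.

Suppose that $u_i<1/2-4\eps$. Take $s=1/2-u_i$ and $N=d_i$, and put $\beta=1/10+s/2+\eps$. Condition \eqref{eq:ranges} asks for $X^\beta\ll K\ll X^{2\beta-3\eps}$. Since $u_t-u_i>1/10+s-\eps>\beta$, there is a first index $j$ with $u_j-u_i\geq\beta$, and we take $K=p_{i+1}\cdots p_j$. If $K>X^{2\beta-3\eps}$, then $j\geq i+2$ and
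\[
X^{1/10}\leq X^{\beta-3\eps}<p_j<p_{j-1}<X^\beta.
\]
The segment ending at $p_j$ would then be exceptional. So $K$ is in the required range.

We now write out all the prime factors $q_1,\dots,q_l$ of $n$. Then $F_{\mathrm{ter}}$ is a signed sum of $O_\tau(1)$ counts, each over a region cut out by $O_\tau(1)$ linear inequalities in the $\log q_i$. None of the bounding hyperplanes is parallel to $\sum_i\log q_i=0$. Cover these regions by $L^{O_\tau(1)}$ cubes of side $1/L$ within $q_i\geq y$.

On each cube that meets a region and the support of $W$, Theorem \ref{thm:tri} shows that the sums of $r$ and $r^\sharp$ agree up to an arbitrary power of $L$. The weight $W$ varies by $o(1)$ on a cube. The cubes meeting a boundary have total $r^\sharp$-mass $o(\mathcal X)$ by the prime number theorem, and hence also total $r$-mass $o(\mathcal X)$. As both sequences are non-negative, we get
\begin{align}\label{eq:Fter}
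\Sigma(F_{\mathrm{ter}})=\Sigma^\sharp(F_{\mathrm{ter}})+o(\mathcal X).
\end{align}

Finally we choose $\eps$ to be a small absolute constant, and then $\tau$ small in terms of $\eps$. By \eqref{eq:positive} and \eqref{eq:FI}--\eqref{eq:Fter} we have $\Sigma(F^-)\geq\mathcal X/20$ for large $X$. This proves Theorem \ref{thm:main} with $\delta=\eps$. \qed

\subsection{The corollaries}
For Corollary \ref{cor:exc}, let $\B$ be the set of primes $\ell\in(H,2H]$ for which the claim fails, with a small enough implied constant. If $|\B|\geq H^{1/2-\delta}$, then $\B$ is $\frac13$-spread, since each $d>1$ divides at most one element. As $\Sg(\ell)\gg1$, this contradicts Theorem \ref{thm:main} for large $H$. We then sum over dyadic intervals.

For Corollary \ref{cor:ex}(i), let $\B$ be the set of values $|g(p)|$ in $(H,2H]$, so that $|\B|\asymp_gH^{1/2}/\log H$. The solutions of $g(m)\equiv0\pmod d$ lie in $\ll_gd^{o(1)}$ classes to a modulus $\gg_gd^{1/2}$. So each $d\leq2H$ divides $\ll_gH^{1/2}d^{-1/2+o(1)}$ elements, and $\B$ is $\frac13$-spread for large $H$.

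For (ii), let $\mathcal D$ be the set of digits. Let $\B$ consist of the $n$-digit integers with digits in $\mathcal D$ and a fixed leading digit $e\neq0$, and take $H=eq^{n-1}-1/2$. If $q^k\leq d$ and $k<n$, then the last $k$ digits of a multiple of $d$ are determined by the others. So $d$ divides at most $|\B||\mathcal D|^{-k}$ elements, and $\B$ is $\frac13$-spread for large $n$. In both cases Theorem \ref{thm:main} applies. \qed

\end{document}
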